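# An approximation scheme for vertex-connectivity survivable-network design in planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We are given a graph with edge costs and a requirement $r(v)\in\{0,\dots,k\}$ at each vertex. We want a cheapest subgraph in which every two vertices $u,v$ are joined by $\min\{r(u),r(v)\}$ internally vertex-disjoint paths. For $k=1$ this is the Steiner tree problem; for larger $k$ the network must survive the failure of vertices.

We give a deterministic polynomial-time approximation scheme for this problem in planar graphs, for every fixed $k$ and arbitrary nonnegative costs. The scheme also handles edge connectivity when no edge may be bought twice. That version was left open, already for requirements in $\{0,2\}$, by Berger and Grigni and by Borradaile and Klein.

## 1 Introduction

A communication network should keep its important sites connected when a few of its switches or links fail. An instance of *$\{0,\dots,k\}$-vertex connectivity design* is an undirected graph $G$ with nonnegative edge costs $c$ and requirements $r:V(G)\to\{0,\dots,k\}$. A subgraph is feasible if it has $\min\{r(u),r(v)\}$ internally vertex-disjoint $u$-to-$v$ paths for all $u\ne v$. We seek a cheapest feasible subgraph, and write OPT for its cost.

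In *edge connectivity design* the paths need only be edge-disjoint. Following Borradaile and Klein [BK16], we call that problem *relaxed* if several copies of an edge may be bought, and *strict* otherwise.

All these problems contain the Steiner tree problem, so they are APX-hard in general graphs and strongly NP-hard in planar graphs. Constant-factor approximations are known for edge connectivity [Jai01] and, for fixed $k$, for vertex connectivity [Nut12]. In planar graphs one hopes for a *polynomial-time approximation scheme* (PTAS): for each fixed $\epsilon>0$, a polynomial-time algorithm whose output costs at most $(1+\epsilon)\mathrm{OPT}$.

**Spanning subgraphs.** When all vertices have the same requirement and costs are uniform, planar schemes were given by Czumaj, Grigni, Sissokho and Zhao [CGSZ04] for requirement two and by Zheng [Zhe17] for requirement three. Neuwohner, Traub and Zenklusen [NTZ25] recently handled every fixed requirement, provided the ratio of the largest to the smallest cost is bounded. These three papers treat both edge and vertex connectivity. For arbitrary costs, Berger and Grigni [BG07] gave a PTAS for strict two-edge connectivity.

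**Beyond spanning.** Borradaile, Klein and Mathieu [BKM09] gave a PTAS for planar Steiner tree. Berger and Grigni asked for one for $\{0,2\}$-edge connectivity. Borradaile and Klein [BK16] obtained it for the relaxed $\{0,1,2\}$ problem and left the strict problem open. Borradaile and Zheng [BZ17] reached requirement three, again for the relaxed problem. These schemes reroute many paths along one cheap path, which is not allowed in the strict problem or for vertex connectivity. To our knowledge, no PTAS was known for either of those two problems with requirements in $\{0,2\}$.

### 1.1 Summary of new results

**Theorem 1.1.** *For every fixed $k$, there is a deterministic PTAS for $\{0,\dots,k\}$-vertex connectivity design in planar graphs.*

In particular, there is a PTAS for subset $k$-connectivity, where all requirements are $0$ or $k$. The theorem remains true if any set of vertices is declared *reliable*, meaning that the paths may share these vertices, though not edges. Declaring every vertex reliable answers the question above.

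**Corollary 1.2.** *For every fixed $k$, there is a deterministic PTAS for strict $\{0,\dots,k\}$-edge connectivity design in planar multigraphs.*

The relaxed problem is the special case in which every edge has $k$ parallel copies. Both statements follow from the next theorem, which also covers single-source connectivity.

**Theorem 1.3.** *Fix $k$. Suppose a planar graph has at most $k$ designated roots, and $r(s,\rho)\le k$ internally vertex-disjoint paths are required between each vertex $s$ and each root $\rho\ne s$. There is a deterministic PTAS for finding a cheapest subgraph that meets these requirements.*

We do not construct a cheap subgraph that contains a near-optimal solution. Instead we keep a fractional guess $x\in[0,1]^E$ of the optimal solution, and cut the graph into nested regions whose boundaries have small $x$-value. A dynamic program over the regions finds a near-optimal solution unless the optimum crosses the boundaries much more often than $x$ does. In that case we learn a direction in which to correct $x$. This outer loop is a form of the round-or-cut method of Carr, Fleischer, Leung and Phillips [CFLP00].

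The main difficulty is that this controls the number of crossings only on average. Our Structure Theorem lets the dynamic program skip heavily crossed boundaries at small cost. We also rely on a recent algorithm of Zhao and Xiao [ZX26] for a fixed number of disjoint paths of minimum total length.

### 1.2 Organization

Section 2 contains basic facts and reduces the first two results to Theorem 1.3. Section 3 gives an exact algorithm for a bounded number of terminals. Section 4 describes the decomposition, states the Structure Theorem, and presents the scheme. The Structure Theorem is proved in Section 5, and the dynamic program is given in Section 6.

## 2 Basics

We identify a subgraph $F$ with its edge set and write $V(F)$ for the ends of its edges. Costs are integers. For a vector $x$ on the edges, $x(F)=\sum_{e\in F}x_e$. Paths from $s$ to $t$ are called *disjoint* if they are internally vertex-disjoint. We assume that $G$ is connected, feasible, and embedded in the plane.

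We use two subroutines, both valid in general undirected graphs with nonnegative costs.

**Theorem 2.1** (Zhao and Xiao [ZX26, Theorem 1]). *For every fixed $j$, a deterministic polynomial-time algorithm finds $j$ vertex-disjoint paths of minimum total cost joining $j$ prescribed pairs of distinct vertices, or reports that none exist.*

**Theorem 2.2** (Nutov [Nut12], with its erratum). *Vertex-connectivity design with one root and requirements at most $k$ has a deterministic polynomial-time $O(k^2)$-approximation.*

### 2.1 Rooted instances

First subdivide every edge. Then replace each reliable vertex $v$ as follows. Add pendant edges if necessary, so that $v$ has degree $m\ge3$. Draw $k$ concentric $m$-cycles joined by $m$ radial paths, called *spokes*, and a centre adjacent to the inner end of every spoke. Attach the edges of $v$, in order, to the outer ends of the spokes. The new edges cost zero, and the centre inherits the requirements of $v$.

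**Lemma 2.3.** *Let $j\le k$, and let $s,t$ be original vertices. An edge set has $j$ edge-disjoint $s$-to-$t$ paths sharing only reliable inner vertices if and only if, together with the new edges, it has $j$ disjoint $s$-to-$t$ paths in the new graph.*

*Proof.* For one direction, contract the replacements. For the other, delete fewer than $j$ vertices, other than $s$ and $t$, from the new graph. Regard each spoke as part of the edge attached to it. Each deleted vertex then lies on at most one of the $j$ paths, so some path survives. Every replacement has an intact cycle, which joins the two spokes of this path. Hence $s$ and $t$ remain connected, and Menger's theorem applies. ∎

For Theorem 1.1, take as roots the $k$ vertices of largest requirement, or all vertices if there are fewer. Keep only the requirements that involve a root. Suppose fewer than $\min\{r(u),r(v)\}$ vertices separate two non-roots $u,v$. They miss some root, and they separate it from $u$ or from $v$. So the discarded requirements are implied by the others.

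It remains to prove Theorem 1.3. A *terminal* is a vertex in a pair with positive requirement. We may assume that $G$ is simple and that no two terminals are adjacent. A subgraph *serves* $s$ if it has $r(s,\rho)$ disjoint $s$-to-$\rho$ paths for every root $\rho\ne s$.

Guess how the components of an optimal solution partition the roots. Treat each part separately, requiring in addition that its roots be connected. Then every minimal feasible solution is connected. Applying Theorem 2.2 to each root gives a connected feasible solution $S$ with $c(S)\le\lambda\,\mathrm{OPT}$, where $\lambda=O(k^3)$.

### 2.2 Cut functions

A *labelling* of a vertex set $A$ is a map $\pi:A\to\{-,0,+\}$. For an edge set $F$, consider the extensions of $\pi$ to all vertices in which no edge of $F$ joins $-$ to $+$. Let $\kappa_F(\pi)$ be the least number of vertices outside $A$ labelled $0$ by such an extension, capped at $k$. It equals $k$ if there is no such extension. We call $\kappa_F$ the *cut function* of $F$ on $A$.

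If $V(F_1)\cap V(F_2)\subseteq A$, the two extensions can be chosen independently, so
$$\kappa_{F_1\cup F_2}=\min\{k,\ \kappa_{F_1}+\kappa_{F_2}\}.\tag{1}$$
By Menger's theorem, nonadjacent $s,t\in A$ are joined by $j\le k$ disjoint paths in $F$ exactly when $|\pi^{-1}(0)|+\kappa_F(\pi)\ge j$ for every $\pi$ with $\pi(s)=-$ and $\pi(t)=+$. Adding $s,t$ to $A$ and applying (1) gives the following.

**Lemma 2.4** (Replacement). *Suppose $\kappa_Q\ge\kappa_{Q_0}$ on $A$. Let $s,t$ be terminals, and suppose $V(C)\cup\{s,t\}$ meets $V(Q\cup Q_0)$ only in $A$. If $C\cup Q_0$ has $j\le k$ disjoint $s$-to-$t$ paths, then so does $C\cup Q$.*

### 2.3 Sentinels

Once we own a piece of a feasible solution, only a few of its terminals need to be checked. The core of the next lemma is the fault-tolerant reachability theorem of Baswana, Choudhary and Roditty [BCR18]. We follow the proof of Lokshtanov, Misra, Saurabh and Zehavi [LMSZ19].

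It uses a fact about *important separators* [Mar06, CLL09]. For nonadjacent $z,t$, there is a family of at most $4^j$ vertex separators of $z$ from $t$, each of size at most $j$, with this property: for every such separator $W$ of size at most $j$, some member of the family leaves reachable from $z$ every vertex that $W$ does.

**Lemma 2.5** (Sentinels). *Let $F$ be feasible, let $F_1\subseteq F$, and let $\partial\supseteq V(F_1)\cap V(F\setminus F_1)$. There is a set $\Sigma$ of at most $(|\partial|+k)(1+k^34^k)$ terminals such that every $F'\supseteq F_1$ that serves $\Sigma$ serves all terminals in $V(F_1)\cup\partial$.*

*Proof.* Add the roots to $\partial$, and put all terminals of $\partial$ into $\Sigma$. Fix a root $\rho$, a number $1\le j\le k$, and $z\in\partial$. Let $N$ be the set of $s\in V(F_1)\setminus\partial$ with $r(s,\rho)=j$. Choose a minimal $N'\subseteq N$ such that, whenever $|W|<j$ and $z$ reaches $N$ in $F_1-W$, it also reaches $N'$. Add $N'$ to $\Sigma$.

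By minimality, for each $s\in N'$ there is a set $W$ with $|W|<j$ such that $s$ is the only vertex of $N'$ reached from $z$ in $F_1-W$. Add a new vertex $t$ adjacent to $N'$. Then $W\cup\{s\}$ separates $z$ from $t$. The corresponding important separator leaves a neighbour of $s$ reachable, so it contains $s$. Hence $|N'|\le j4^j$, which gives the size bound.

Now suppose fewer than $j=r(s,\rho)$ vertices $W$ separate some $s\in V(F_1)\setminus\partial$ from $\rho$ in $F'$. Follow an $s$-to-$\rho$ path of $F-W$ to its first vertex $z\in\partial$. This part lies in $F_1$. So $z$ reaches some $s'\in\Sigma$ with $r(s',\rho)=j$ in $F_1-W$. Then $W$ separates $s'$ from $\rho$ in $F'$, and $F'$ does not serve $\Sigma$. ∎

## 3 An exact algorithm for a bounded number of terminals

**Theorem 3.1.** *Fix $k$ and $q$. Given a graph with edge costs, a set $A$ of at most $q$ vertices, and a function $\tau$ from the labellings of $A$ to $\{0,\dots,k\}$, we can find in polynomial time a cheapest edge set $Q$ with $\kappa_Q\ge\tau$, if there is one.*

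The point is that a minimal solution has few vertices of degree at least three. Xu and Han [XH13] study bounds of this kind. We use a pumping argument in the style of Lagergren and Arnborg [LA91].

*Proof.* Let $Q$ be inclusion-minimal with $\kappa_Q\ge\tau$. By Menger's theorem, $Q$ is a union of at most $k3^q$ paths with ends in $A$. So its degrees are bounded. Call $v\notin A$ a *branch vertex* if it has degree at least three in $Q$. We bound the number of branch vertices.

A set of $\tau(\pi)$ vertices outside $A$ is *tight* for $\pi$ if, together with $\pi^{-1}(0)$, it separates $\pi^{-1}(-)$ from $\pi^{-1}(+)$ in $Q$. Every branch vertex $v$ lies in a tight set. Indeed, deleting an edge at $v$ leaves a separator of size less than $\tau(\pi)$ for some $\pi$, and adding $v$ makes it a separator of $Q$.

Fix a labelling $\pi$ that has a tight set. Take $\tau(\pi)$ paths from $\pi^{-1}(-)$ to $\pi^{-1}(+)$ whose interiors are disjoint and avoid $A$. Each tight set has one vertex on each path. By the usual uncrossing of minimum separators, taking the earlier vertex of two tight sets on every path gives a tight set, and so does taking the later. Hence there is a sequence $W_1,W_2,\dots$ of tight sets, monotone along every path, that covers every vertex in a tight set.

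Let $Q_i$ consist of the edges with an end reachable from $\pi^{-1}(-)$ in $Q-W_i-\pi^{-1}(0)$. Colour $i$ by the cut function of $Q_i$ on $A\cup W_i$, naming each vertex of $W_i$ by its path. The number of colours is bounded.

Let $i$ and $i'$ be the first and last indices of one colour. Form $Q'\subseteq Q$ by keeping, out of $Q_{i'}\setminus Q_i$, only the segments of the paths from $W_i$ to $W_{i'}$. Contracting these segments glues $Q_i$ to $Q\setminus Q_{i'}$. By (1), the result has the same cut function on $A$ as $Q$. Undoing the contraction only restores subdivided edges between the two copies of a vertex, and cannot decrease the cut function: a segment that contains a $0$ contracts to a $0$, and any other segment has a single label.

So $Q'=Q$ by minimality. The vertices strictly between $W_i$ and $W_{i'}$ on the paths therefore have degree two. Thus every branch vertex lies in the first or last set of some colour, for some $\pi$, and their number is bounded.

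The algorithm enumerates the branch vertices, the edges of $Q$ incident with them or with $A$, and the way the other ends of these edges are paired by paths. A vertex may be paired with itself. The remaining paths are vertex-disjoint and avoid $A$ and the branch vertices, so Theorem 2.1 finds a cheapest system with the same ends. Exchanging one system for the other does not change the cut function. We return the cheapest valid result. ∎

## 4 A PTAS framework

In Sections 4.1–4.4, a vector $x\in[0,1]^{E(G)}$ is given. It need not satisfy any connectivity constraints.

### 4.1 The skeleton

We need a deterministic form of the strong-diameter decomposition of Abraham, Gavoille, Malkhi and Wieder [AGMW10], which refines that of Klein, Plotkin and Rao [KPR93]. The proof uses their ideas. Put $\Delta=10^5$.

**Lemma 4.1.** *In a planar multigraph with lengths $x_e\in[0,1]$ and costs $c$, we can find in polynomial time edges of total cost at most $3\,c\cdot x$ whose deletion leaves components of diameter at most $\Delta$, measured within the components.*

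*Proof.* Let $M=c\cdot x$. If $M=0$, delete all edges of positive length. Otherwise, give the mass $c_ex_e$ of each edge to one of its ends.

Perform three rounds. In round $i$, choose a root in each current component and compute distances from it. Cut the real line into intervals of length $20^i$ with a random offset, and delete the edges whose ends fall in different intervals. For $i\ge2$, a vertex whose distance is within $20^{i-1}$ of an end of its interval becomes *spoiled*. The expected cost of the round is at most $M/20^i$, and the expected mass spoiled is at most $M/10$. Only polynomially many offsets behave differently, so we can choose one minimizing the sum. Over the three rounds, cost and spoiled mass together are less than $M/2$.

Let $\Lambda_3$ be a final component, and let $\Lambda_i\supseteq\Lambda_3$ be its component after round $i$. Let $B_i$ be the set of vertices of $\Lambda_{i-1}$ whose distances lie below the interval of $\Lambda_i$. The sets $B_1,B_2,B_3,\Lambda_3$ are disjoint, and each is connected or empty.

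From an unspoiled $v\in\Lambda_3$, follow a shortest path towards the root of round $i$ for as long as it stays in $\Lambda_i$. This *tail* has length less than $20^i$. As $v$ is unspoiled, later rounds do not cut it, so it lies in $\Lambda_3$. It ends next to $B_i$, or at the root if $B_i$ is empty.

Suppose three unspoiled vertices have pairwise distances above $2\cdot20^3$ in $\Lambda_3$. Tails of different vertices are then disjoint, so no $B_i$ is empty, and we obtain a $K_{3,3}$ minor. Hence at most two centres suffice to bring all unspoiled vertices of $\Lambda_3$ within distance $2\cdot20^3$.

Cut at the cheapest radius in $[2\cdot20^3,\,2\cdot20^3+1]$ around the set of centres. Over all components this costs at most $M$. The pieces cut off have diameter at most $\Delta$. Only spoiled vertices remain, so the remaining edges have mass at most $M/2$. Recursing on them gives total cost at most $\frac32M(1+\frac12+\cdots)=3M$. Every phase removes a vertex, so the time is polynomial. ∎

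Apply the lemma to the dual of $G$ with the edges of $S$ deleted. Add the resulting edges to $S$, and let $H$ be the component containing $S$. We call $H$ the *skeleton*. It satisfies $c(H)\le c(S)+3\,c\cdot x$ and has two further properties.

- **(H1)** $H$ is connected and feasible.
- **(H2)** Let $f$ be a face of $H$. Any two faces of $G$ in $f$ that touch the boundary of $f$ are joined by a dual path inside $f$ of $x$-length at most $\Delta$.

For (H2), walk inside $f$ close to its boundary. The walk crosses no deleted edge, so it stays in one component of the decomposition.

### 4.2 Slabs

We next apply the shifting technique [Bak94, Kle08] to $H$. Buying overlapping layers that no small cut can cross is the approach of Neuwohner, Traub and Zenklusen [NTZ25]; see also [Zhe17].

The vertices on the infinite face of $H$ have *level* 1. Those on the infinite face after their removal have level 2, and so on. An *$i$-cycle* is a cycle on the boundary of the infinite face of the subgraph of $H$ induced by levels $i$ and higher. We use the standard properties of this peeling:

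- The $i$-cycles have disjoint interiors and share no edges.
- A vertex of $H$ is strictly inside an $i$-cycle exactly when its level exceeds $i$.
- Each vertex of level $i+1$ shares a face of $H$ with a vertex of level $i$.

The *depth* of an edge of $G$ is the number of these cycles, over all $i$, that strictly enclose its interior.

Fix $L>k$ and a shift $a_0\in\{1,\dots,L\}$. Let $B$ be the union of the $i$-cycles with $(i-a_0)\bmod L\le k$. Let $B'$ be the set of edges whose depth $i$ satisfies $(i-a_0)\bmod L<k$. By averaging, we can choose $a_0$ so that
$$c(B)+\sum_{e\in B'}c_ex_e\le\frac{k+1}{L}\bigl(c(H)+c\cdot x\bigr).\tag{2}$$

For each $a$-cycle with $a\equiv a_0\pmod L$, we define an instance called a *slab*. Its *holes* are the exterior of this cycle and the interiors of the $(a+L+k)$-cycles inside it. One more slab has $a=a_0-L$; its holes are the interiors of all $(a_0+k)$-cycles.

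Delete everything strictly inside each hole. Put in its place a reliable *hub*, joined by $k$ parallel edges to every vertex of the bounding cycle. Map each deleted vertex to its hub, and transfer the roots and requirements along this map. Take maxima when pairs coincide, and drop pairs mapped to one vertex. Finally, replace the hubs as in Section 2.1. All new edges and all edges of $B$ cost zero in the slab.

A subgraph of $G$ *induces* a subgraph of the slab, consisting of its surviving edges, the surviving edges of $B$, and the new edges. An edge outside $B$ belongs to two slabs only if it is in $B'$, and it never belongs to more.

**Lemma 4.2.** *A feasible solution induces a feasible solution in every slab. Conversely, choose a feasible solution in every slab. Their edges in $G$, together with $B$, form a feasible solution $Z$.*

*Proof.* For the first claim, send each excursion of a path into a hole through the hub, and use Lemma 2.3.

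For the second, suppose a set $W$ of fewer than $r(s,\rho)$ vertices separates $s$ from $\rho$ in $Z$. Some closed curve separates $s$ from $\rho$ in the plane and meets $Z$ only in $W$. Take the innermost cycle that defines a slab and strictly encloses the curve. If there is none, take the outermost slab.

If the curve met the closure of an inner hole of this slab, it would meet $k$ nested cycles of levels $a+L,\dots,a+L+k-1$. These are vertex-disjoint cycles of $B$, whereas $|W|<k$. So the curve avoids the closures of all holes. Then $W$ separates the images of $s$ and $\rho$ in the solution of this slab, a contradiction. ∎

The subgraph induced by $H$ is the skeleton of the slab. It satisfies (H1) and (H2). Descending through the levels shows also:

- **(H3)** The vertex-face incidence graph of the skeleton has radius $O(L)$.

### 4.3 The tree and its regions

Except in Section 4.5, $G$ and $H$ now denote one slab and its skeleton. We assume it has a positive requirement, since otherwise there is nothing to solve.

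Draw a small disk around each vertex $v$ of $H$. The points where edges of $H$ cross its bounding circle are the *nodes of $v$*. The nodes form a cubic plane graph. Its edges are the *circle edges* between consecutive nodes, and the *long edges*, which are the parts of edges of $H$ outside the disks.

The duals of the circle edges form the vertex-face incidence graph. Take a breadth-first tree of that graph. The edges not dual to it form a spanning tree $T$ on the nodes, and $T$ contains every long edge. By (H3), every fundamental cut of $T$ is dual to a cycle with at most $d=O(L)$ edges. Root $T$ at a leaf, so that each node has at most two children. Let $T[y,y']$ denote the path in $T$ between $y$ and $y'$.

For a node $b$, let $T_b$ be its subtree, and let $H_b$ be the set of edges of $H$ with both nodes in $T_b$. A *pivot* of $b$ is a vertex with nodes both inside and outside $T_b$. The set $P_b$ of pivots has size at most $d$.

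Consider the sets $V'\subseteq V(G)$ for which $V'\cap V(H)$ consists of the vertices with all their nodes in $T_b$. Let $f_b(V')$ be the $x$-value of the edges outside $H$ that join $V'$ to $V(G)\setminus(V'\cup P_b)$. Let $V_b$ be the inclusion-minimal minimizer of $f_b$, found by a minimum-cut computation, and let $\mathrm{cut}(b)$ be the corresponding edge set. For the root, take $V_b=V(G)$.

The *region* $E_b$ consists of $H_b$ and the edges outside $H$ with one end in $V_b$ and the other in $V_b\cup P_b$. Thus $V(E_b)\subseteq V_b\cup P_b$. An edge that touches $V_b$ but is not in $E_b$ either lies in $\mathrm{cut}(b)$ or is the long edge above $b$.

**Lemma 4.3.** *Every node satisfies $x(\mathrm{cut}(b))\le d\Delta$. If $b$ is a descendant of $a$, then $V_b\subseteq V_a$ and $E_b\subseteq E_a$. If $a$ and $b$ are incomparable, then $V_b\cap(V_a\cup P_a)=\emptyset$ and $E_a\cap E_b=\emptyset$.*

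*Proof.* Draw the dual cycle of the fundamental cut above $b$ as a closed curve, using (H2) in each face of $H$ it visits. It enters only disks of pivots. Within faces of $H$, it crosses edges of total $x$-value at most $d\Delta$. The non-pivots on the side of $T_b$ form a set $V'$ with $f_b(V')\le d\Delta$.

The following uncrossing inequalities hold edge by edge. If $b$ is a descendant of $a$,
$$f_b(V_b\cap V_a)+f_a(V_a\cup V_b)\le f_b(V_b)+f_a(V_a).$$
If they are incomparable,
$$f_b(V_b\setminus V_a)+f_a(V_a\setminus V_b)\le f_b(V_b)+f_a(V_a).$$
Minimality gives $V_b\subseteq V_a$ in the first case and $V_b\cap V_a=\emptyset$ in the second. The rest follows from the definitions. ∎

### 4.4 Structure Theorem

Put the cost of each edge of $H$ on the upper of its two nodes, and call the resulting node weights $w$. Define $\nu$ from the leaves upward by
$$\nu(y)=w(y)+\nu(y_1)+\tfrac{15}{16}\,\nu(y_2).$$
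Here $y_1,y_2$ are the children of $y$, ordered so that $\nu(y_1)\ge\nu(y_2)$, and a missing child counts zero. We call $y_1$ *heavy* and $y_2$ *light*; an only child is heavy. Note that $w(y)\le\nu(b)$ for every $y\in T_b$.

Let $\iota(y)=w(y)+\nu(y_2)$. Summing the recurrence gives $\nu(\text{root})=c(H)-\frac1{16}\sum_y\nu(y_2)$, so
$$\sum_y\iota(y)\le17\,c(H).\tag{3}$$
With full subtree weights in place of $\nu$, this sum could be larger by a logarithmic factor. Paying for a few downward paths instead of a whole subtree is in the spirit of Borchers and Du [BD97].

A *trunk* is a set $U$ of nodes closed under taking ancestors. A node *hangs* from $U$ if it is not in $U$ but its parent is. Put
$$\Psi_b(U)=w(U\cap T_b)+\sum\{\nu(h):h\in T_b\text{ hangs from }U\}.$$
A *cluster system* in an edge set $F$ is a family of disjoint vertex sets $\Gamma_v$, one for each $v\in V(H)$. Each $\Gamma_v$ is connected in $F$ and meets $V(H)$ exactly in $v$. The clusters need not cover $V(G)$.

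From here on, constants hidden in $O(\cdot)$ depend only on $k$ and $d$.

**Theorem 4.4** (Structure Theorem). *Let $U_0$ be a nonempty trunk. Let $F\subseteq E(G)$ contain $H_h$ for every $h$ hanging from $U_0$, and fix a cluster system in $F$. If $F$ serves a set $\Sigma$ of at most $m$ terminals, where $m\ge1$, then there are a subgraph $F'\subseteq F$ serving $\Sigma$ and a trunk $U\supseteq U_0$ such that*

1. *every vertex of $H$ whose cluster meets $V(F')$ has a node in $U$, and*
2. *$\Psi_h(U)=O(m^{1/4})\,\nu(h)$ for every $h$ hanging from $U_0$.*

Part 1 implies, for every $h$ hanging from $U_0$, that
$$c(F'\cap H_h)\le d^2\,\Psi_h(U).\tag{4}$$
Indeed, if $h'$ hangs from $U$, an edge of $F'\cap H_{h'}$ joins two pivots of $h'$. There are at most $d^2$ such edges, each of cost at most $\nu(h')$. All other edges of $H_h$ are counted in $w(U\cap T_h)$.

In Section 6 we use the Structure Theorem to prove the following.

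**Theorem 4.5.** *Fix $k$, $d$ and $\eta>0$. Given a slab, we can compute in polynomial time a feasible solution $Z$ and a vector $p\ge0$, zero on $H$, such that $p\cdot x\le\eta\,c(H)$ and*
$$c(Z)\le c(X)+p(X)\quad\text{for every feasible }X.$$

### 4.5 Approximation scheme

We return to the whole instance. If $c(S)=0$, output $S$. Otherwise delete all edges costing more than $c(S)$ and keep the component containing $S$. Let $m$ be its number of edges, and put
$$\delta=\frac{\epsilon}{3\lambda},\qquad L=\Bigl\lceil\frac{18(k+1)}{\delta}\Bigr\rceil,\qquad\eta=\frac\delta{28},$$
where we assume $\epsilon\le1$. Start with $x=0$, repeat the following steps $4m^2+1$ times, and output the cheapest solution recorded.

1. If $c\cdot x>2c(S)$, set $g=-c/c(S)$ and go to Step 5.
2. Compute the skeleton and the slabs for $x$.
3. Apply Theorem 4.5 to each slab. Record the solution $Z$ given by Lemma 4.2.
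4. Let $p$ be the sum of the vectors returned, increased by $c_e$ on each $e\in B'$. Set $g_e=\min\{1,\ p_e/(2\delta\,c(S))\}$.
5. Add $g/(2m)$ to $x$, and clip each coordinate to $[0,1]$.

*Proof of Theorem 1.3.* Let $X$ be an optimal solution and $\chi$ its incidence vector. In Step 2 the skeleton costs at most $7c(S)$, so the skeletons of the slabs cost at most $14c(S)$ in total. By (2), Lemma 4.2 and Theorem 4.5,
$$p\cdot x\le\delta\,c(S),\qquad c(Z)\le\mathrm{OPT}+p(X)+\delta\,c(S).$$

Suppose every recorded solution costs more than $\mathrm{OPT}+3\delta\,c(S)$. Then $p(X)>2\delta\,c(S)$ in Step 4, so $g\cdot\chi\ge1$, while $g\cdot x\le\frac12$. The vector of Step 1 also satisfies $g\cdot(\chi-x)\ge\frac12$.

In both cases $\|g\|^2\le m$, and clipping does not increase the distance to $\chi$. So each iteration decreases $\|\chi-x\|^2$ by at least $\frac1{2m}-\frac1{4m}=\frac1{4m}$. This quantity starts at no more than $m$, a contradiction. Hence the output costs at most $\mathrm{OPT}+3\delta\,c(S)\le(1+\epsilon)\mathrm{OPT}$.

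By the formula for $p$ in Section 6.3, all the vectors $g$ have a common denominator of polynomial bit length. So the running time is polynomial. ∎

## 5 Proof of the Structure Theorem

In one *round* we enlarge a trunk by adding, for each hanging node $h$, at most one downward path starting at $h$. Thus $j$ rounds suffice to add any $j$ nodes of every hanging subtree.

### 5.1 Rerouting the paths of one pair

**Lemma 5.1.** *In the setting of Theorem 4.4, suppose $F$ has $j\le k$ disjoint paths between terminals $s$ and $t$. Then it has $j$ such paths whose union satisfies part 1 for a trunk obtained from $U_0$ in at most $2+k(18d+4)$ rounds.*

*Proof.* Use two rounds to add a node of $s$ and a node of $t$. We add paths one at a time. Suppose we have $i<j$ paths that satisfy part 1 for the trunk $U$. Call a vertex of $H$ *marked* if it has a node in $U$, and call all its nodes marked too. This term refers to $U$ throughout the step.

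Take an augmenting path $P$ in the usual residual network with split vertices. As a walk in $F$, it uses at most four edges at each vertex. Clusters of unmarked vertices carry no flow. So a subwalk between two vertices of such clusters may be replaced by any walk in $F$ through such clusters, and the result is still augmenting.

We would like to shortcut $P$ along each hanging subtree. The obstacle is that these subtrees can pass through marked vertices, which may be saturated. The first three stages below use planarity to remove this obstacle.

**Arcs.** Let $h$ hang from $U$. The marked vertices with nodes in $T_h$ are pivots of $h$. On their circles, keep the nodes in $T_h$, and keep the circle edges between such nodes that no edge of $P$ meets, even at an end. Every marked vertex has a node outside $T_h$, so what we keep is a collection of paths, called *arcs*. There are at most $9d$ arcs, since the fundamental cut has at most $d$ edges and $P$ meets at most $8d$ of these circle edges.

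Let $y',y''$ be distinct nodes of an arc $\alpha$ of the vertex $v$. Close $T[y',y'']$ by a chord through the disk of $v$ to obtain a Jordan curve. The chord divides the disk into two parts, which lie on opposite sides of the curve. Call *inside* the side containing the part bounded by $\alpha[y',y'']$. We claim:

> $(*)$ Among the marked nodes not on the curve, exactly those of $\alpha[y',y'']$ are inside. All marked vertices other than $v$ are outside.

For nodes of $v$ this is immediate. The trunk $U$ is connected, avoids the curve, and contains a node of $v$ that is not on $\alpha$. So $U$ is outside. The open disk of any other marked vertex avoids the curve and borders a node of $U$, so it is outside as well. This proves $(*)$.

**Separate.** Use $18d$ rounds to add both ends of every arc, obtaining a trunk $U'$. Suppose a subtree $T_{h'}$ hanging from $U'$ contains a node of an arc $\alpha$. It avoids the curve defined by the ends of $\alpha$, so it lies inside that curve. By $(*)$, all marked nodes of $T_{h'}$ lie on $\alpha$.

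In each such subtree, add the first and last of these nodes along $\alpha$, say $y_1$ and $y_2$. This takes two more rounds and gives a trunk $U''$.

**Avoid pockets.** Suppose a subtree $T_{h''}\subseteq T_{h'}$ hanging from $U''$ contains a marked node $y$. Then $y$ lies strictly between $y_1$ and $y_2$ on $\alpha$, and $y\notin T[y_1,y_2]$. All marked nodes of $T[y_1,y_2]$ lie on $\alpha$. So this path has a subpath $T[y',y'']$, with no marked inner node, whose ends lie on $\alpha$ on opposite sides of $y$.

This subpath is not a single circle edge, since $y$ lies between its ends on one side of the circle and a node of $U$ lies between them on the other. Its inner nodes therefore belong to a nonempty set $N$ of unmarked vertices, and $N$ is connected in $F$.

Consider the curve of $y',y''$. The *pocket* is the set of vertices of $G$ inside it, other than $v$ and those of $N$. It has three properties.

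- An edge with no end in $N\cup\{v\}$ avoids the curve. So every edge leaving the pocket ends in $N\cup\{v\}$.
- An edge from the pocket to $v$ crosses the circle of $v$ on $\alpha[y',y'']$. So it is not an edge of $P$.
- By $(*)$, neither $s$ nor $t$ is in the pocket.

Thus $P$ enters and leaves the pocket only through $N$. The same holds for any $s$-to-$t$ walk whose edges at marked vertices are edges of $P$.

The subtree $T_{h''}$ avoids the curve and contains $y$, so it is inside. If a vertex $u$ has a node in $T_{h''}$ and none in $U''$, then $u\notin N\cup\{v\}$, and its whole cluster lies in the pocket. Call the vertices of such clusters *trapped*.

While the walk visits a trapped vertex, take the maximal subwalk through it in the corresponding pocket, and replace it by a walk within $N$. The vertices of $N$ are unmarked and have nodes in $U''$. So this adds no trapped vertex and no edge at a marked vertex. Eventually the walk has no trapped vertex.

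**Shortcut.** Process in turn the subtrees hanging from $U''$ that have no marked node. Consider the clusters of the vertices with a node in such a subtree. If the walk visits them, let its first and last visits be in $\Gamma_u$ and $\Gamma_{u'}$, and choose nodes $z$ of $u$ and $z'$ of $u'$ in the subtree. Replace the part between these visits by a path in $\Gamma_u$, the walk in $H$ along $T[z,z']$, and a path in $\Gamma_{u'}$. Add $z$ and $z'$ to the trunk. Over all subtrees this takes two rounds.

Every vertex introduced in this stage lies in the cluster of a vertex with a node in the final trunk. Every old visit to the cluster of a vertex with no node in $U''$ has been removed or replaced. So the walk satisfies part 1. Extract an augmenting path from it and augment. We obtain $i+1$ paths satisfying part 1, using $18d+4$ rounds. ∎

### 5.2 Analysis of cost

We measure trunks by their Horton–Strahler number. Set $\mathrm{ord}_y(U)=0$ if $y\notin U$. Otherwise set $\mathrm{ord}_y(U)=\max\{j_1,j_2+1\}$, where $j_1\ge j_2$ are the values at the children of $y$, and missing children count zero.

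**Lemma 5.2.**

1. *A round increases $\mathrm{ord}_y$ by at most one.*
2. *$\Psi_y(U)\le(16/15)^{\mathrm{ord}_y(U)}\,\nu(y)$.*
3. *If $y\in U=\bigcup_iU_i$, then $(4/3)^{\mathrm{ord}_y(U)}\le\Phi(y)$, where $\Phi(y)=\sum_{i:\,y\in U_i}2^{\mathrm{ord}_y(U_i)}$.*

*Proof.* All three follow by induction from the leaves. For the first, a downward path has order one, and raising both $j_1$ and $j_2$ by at most one raises the order by at most one.

The second is clear if $y\notin U$. Otherwise let $j=\mathrm{ord}_y(U)$. One child $y'$ has order at most $j$, and the other child $y''$ has order at most $j-1$. Hence
$$\Psi_y(U)\le(16/15)^j\bigl(w(y)+\nu(y')+\tfrac{15}{16}\nu(y'')\bigr)\le(16/15)^j\,\nu(y).$$

For the third, the same fact about the children, applied to each $U_i$, gives $\Phi(y')+\Phi(y'')\le\frac32\Phi(y)$. Each of the two terms is also at most $\Phi(y)$. The claim is clear if $j=1$, and it follows by induction if a child has order $j$. Otherwise both children have order $j-1\ge1$, and $\Phi(y)\ge\frac23\cdot2\cdot(4/3)^{j-1}=(4/3)^j$. ∎

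*Proof of Theorem 4.4.* Apply Lemma 5.1 separately to each of the at most $km$ pairs $(s,\rho)$ with $s\in\Sigma$ and $r(s,\rho)>0$. Let $F'$ be the union of the paths, and let $U$ be the union of $U_0$ and the trunks. Part 1 holds.

If $h$ hangs from $U_0$, each of the trunks has order at most $j_0=2+k(18d+4)$ at $h$. Since $(16/15)^4<4/3$, Lemma 5.2 gives $\Psi_h(U)\le(km\,2^{j_0})^{1/4}\,\nu(h)$. ∎

## 6 Dynamic Program

We prove Theorem 4.5. Let $K\ge d+1$ be a constant, chosen in Section 6.3, and let $q=O(K)$ be large enough for the sets $A$ in the proof of Lemma 6.1.

### 6.1 The table

For each node $a$ we compute a list $\mathcal F_a$ of subsets of $E_a$. As in dynamic programs for graphs of bounded treewidth [CDELV18], we keep one partial solution for each behaviour at the boundary. Here the boundary is unknown, so we try every possibility.

Let $A$ be a set of at most $2K+k$ vertices containing $P_a$ and the roots. The *type* of $Z\subseteq E_a$ on $A$ records two things:

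- the cut function of $Z$ on $A$;
- for every labelling $\pi$ of $A$, root $\rho$ and $1\le j\le k$, the minimum of $\kappa_Z(\pi,\,s\mapsto-)$ over all $s\in V_a\setminus A$ with $r(s,\rho)=j$.

The number of types is bounded. Suppose $V(C)\cap V_a\subseteq A$. By (1) and Menger's theorem, whether $C\cup Z$ is feasible depends only on $C$ and the type of $Z$. The second item handles the terminals in $V_a\setminus A$, and the first handles all others.

We generate *candidates* at $a$. For each $A$ and each type, $\mathcal F_a$ keeps a cheapest candidate.

### 6.2 The filling procedure

For an edge set $J$ and a vertex set $D$, define a list $\mathcal Q(J,D)$ as follows. For every set $A$ of at most $q$ vertices and every $\tau$, apply Theorem 3.1 to the edges of $J$ with both ends in $D\cup A$, and include the result.

Nodes are processed from the leaves upward. There are two kinds of candidate.

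**Merge.** Let $b_i$ range over the children of $a$, if any. Put $J=E_a\setminus\bigcup_iE_{b_i}$ and $D=V_a\setminus\bigcup_iV_{b_i}$. The candidates are the sets $Q\cup\bigcup_iZ_i$ with $Z_i\in\mathcal F_{b_i}$ and $Q\in\mathcal Q(J,D)$.

**Jump.** Follow heavy children from $a$ down to a leaf, and append a dummy node $\bot$. All sets associated with $\bot$ are empty, except that $\mathcal F_\bot=\{\emptyset\}$. Let $b\ne a$ be any node of this path, and let $\Pi$ be the part of the path strictly above $b$. The *side trees* are the subtrees rooted at the light children of nodes in $\Pi$. Put $J=E_a\setminus E_b$ and $D=V_a\setminus V_b$.

Perform the following *sweep*. Start with the feasible solution $H$, and visit the side trees one after another, each in postorder. At node $y$, find a cheapest member of $\mathcal F_y$ that can replace the part of the current solution in $E_y$ without losing feasibility. If there is one and it lowers the cost, make the replacement.

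The result has the form $(H\setminus J)\cup R$ with $R\subseteq J$. The candidates are the sets $Z\cup R\cup Q$ with $Z\in\mathcal F_b$ and $Q\in\mathcal Q(J,D)$.

**Running time.** Every list has polynomial size, and a candidate combines at most three list members. Types and feasibility are computed by maximum flows. So the table is filled in polynomial time.

### 6.3 Correctness

Fix a feasible $X$ and put $Y=X\cup H$. Let $\partial_b$ consist of $P_b$ and the vertices of $V_b$ incident with $Y\setminus E_b$.

A node $b$ is *good* if $|X\cap\mathrm{cut}(b)|\le K$, and *bad* otherwise. A good node has $|\partial_b|\le K+d+1\le2K$. The root and $\bot$ are good. A node is *troubled* if it or one of its children is bad. Put
$$\mathrm{err}(b)=\beta\sqrt K\sum\{\iota(y):y\in T_b\text{ is troubled}\},$$
where $\beta$ is a sufficiently large constant depending only on $k$ and $d$.

A *context* for $b$ is a set $C\subseteq E(G)\setminus E_b$ with $V(C)\cap V_b\subseteq\partial_b$. By Lemma 4.3, each of the following is a context for $b$, as is any union of them:

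- a subset of $Y\setminus E_b$;
- a subset of $E_y$, where $y$ is incomparable with $b$;
- a context for an ancestor $a$ of $b$, because $\partial_a\cap V_b\subseteq\partial_b$.

**Lemma 6.1.** *Let $a$ be good, let $C$ be a context for $a$, and let $X_0\subseteq Y\cap E_a$ be such that $C\cup X_0$ is feasible. Then some $Z^*\in\mathcal F_a$ makes $C\cup Z^*$ feasible and has $c(Z^*)\le c(X_0)+\mathrm{err}(a)$.*

*Proof.* We use induction from the leaves; the claim for $\bot$ is trivial. It suffices to find a suitable candidate, since $\mathcal F_a$ keeps one that is no more expensive and has the same type on the union of $\partial_a$ and the roots.

**Case 1: all children of $a$ are good.** We use a merge. For each child $b_i$ in turn, induction lets us replace $X_0\cap E_{b_i}$ by some $Z_i\in\mathcal F_{b_i}$.

Let $A$ consist of $\partial_a$, the sets $\partial_{b_i}$, and the vertex to which the node $a$ belongs. The edges of $Q_0=X_0\cap J$ have their ends in $D\cup A$. The set $C\cup\bigcup_iZ_i$ touches $D$ only in $A$. A terminal in $D$ either has the node $a$ or is a pivot of a child, so it is in $A$.

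The list $\mathcal Q(J,D)$ contains a set $Q$ on the vertices $D\cup A$ with $\kappa_Q\ge\kappa_{Q_0}$ on $A$ and $c(Q)\le c(Q_0)$. By Lemma 2.4, $Q\cup\bigcup_iZ_i$ is a suitable candidate.

**Case 2: $a$ has a bad child.** We use the jump to the first good node $b$ below $a$ on the heavy path. All nodes of $\Pi$ are then troubled. By induction, replace $X_0\cap E_b$ by some $Z\in\mathcal F_b$. Put $X_J=X_0\cap J$ and $\partial=\partial_a\cup\partial_b$. Then $C\cup Z\cup X_J$ is feasible, and
$$c(Z)\le c(X_0\cap E_b)+\mathrm{err}(b).\tag{5}$$
We will divide $X_J$ into disjoint parts that pay for $R$ and for $Q$.

*Sentinels.* The sets $C\cup Z$ and $X_J$ share only vertices of $\partial$, and so do $H\setminus J$ and $R$. Apply Lemma 2.5 to $C\cup Z$ within $C\cup Z\cup X_J$, and to $R$ within $(H\setminus J)\cup R$. Let $\Sigma$ be the union of the two sets obtained, so $|\Sigma|=O(K)$.

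A terminal outside $V(C\cup Z)\cup\partial$ is incident with $X_J$, so it lies in $D\setminus\partial$. It is then not incident with $H\setminus J$, so it lies in $V(R)$. Therefore every supergraph of $C\cup Z\cup R$ that serves $\Sigma$ is feasible.

*Clusters and cores.* Start with $\Gamma_v=\{v\}$ for every $v\in V(H)$, and visit the nodes $y$ of the side trees in postorder. While some edge of $X_J$ inside $V_y$ joins a clustered vertex to an unclustered one, add the latter to the cluster of the former.

Let $I_y$ be the set of vertices of $V_y$ that are clustered when $y$ is finished. The sets $V_y$ are nested or disjoint, so $I_y$ is covered by clusters $\Gamma_v$ with $v\in V_y$. Let $\mathrm{core}(y)$ be the set of edges of $X_J\cap E_y$ with an end in $I_y$. All ends of these edges lie in $I_y\cup P_y$.

*The choice of $Q$.* Apply the Structure Theorem to $F=C\cup Z\cup X_J\cup(H\cap J)$, these clusters, and $\Sigma$, with $U_0$ the complement of the side trees. We obtain $F'$ and $U$.

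While a bad node $y$ hangs from $U$, add it to $U$. Let $\Pi'$ be the set of nodes added, and let $\mathcal H$ be the set of nodes hanging from the final $U$. Every node of $\mathcal H$ is good, and part 1 of the theorem still holds. Put
$$\Psi=w\bigl(U\cap(T_a\setminus T_b)\bigr)+\sum_{h\in\mathcal H}\nu(h).$$
Adding a node $y$ increases this quantity by at most $\iota(y)$. So part 2 gives
$$\Psi=O(K^{1/4})\sum_{y\in\Pi\cup\Pi'}\iota(y).\tag{6}$$

Let $Q_0=F'\cap J$, and let $A$ consist of $\partial$, $\Sigma$ and the roots. The edges of $Q_0\subseteq Y\cap J$ have their ends in $D\cup A$, and $C\cup Z$ touches $D$ only in $A$. Choose $Q\in\mathcal Q(J,D)$ on the vertices $D\cup A$ with $\kappa_Q\ge\kappa_{Q_0}$ on $A$ and $c(Q)\le c(Q_0)$. By Lemma 2.4, $C\cup Z\cup Q$ serves $\Sigma$. Hence $C\cup Z\cup R\cup Q$ is feasible.

For $h\in\mathcal H$, no vertex of $V(H)\cap V_h$ has a node in $U$. By part 1, $F'$ avoids $I_h$, and so uses no edge of $\mathrm{core}(h)$. With (4), this gives
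$$c(Q)\le c(X_J)-\sum_{h\in\mathcal H}c(\mathrm{core}(h))+d^2\Psi.\tag{7}$$

*The cost of $R$.* Let $h\in\mathcal H$, and let $C_h$ be the part of the current solution outside $E_h$ when the sweep visits $h$. It is a context for $h$. Just before the sweep entered $T_h$, the current solution was $C_h\cup H_h$, so this set is feasible.

Apply Lemma 2.5 to $C_h$ within $C_h\cup H_h$, and to $\mathrm{core}(h)$ within $C\cup X_0$. In both cases the shared vertices lie in $\partial_h$. We obtain a set $\Sigma_h$ of $O(K)$ terminals.

A terminal outside $V(C_h)\cup\partial_h$ lies in $V_h\setminus\partial_h$. It belongs to $V(H)$, hence to $I_h$, so its edges in $C\cup X_0$ lie in $\mathrm{core}(h)$. Therefore every supergraph of $C_h\cup\mathrm{core}(h)$ that serves $\Sigma_h$ is feasible.

Apply the Structure Theorem to $C_h\cup H_h$ and $\Sigma_h$, with singleton clusters and the trunk $T\setminus T_h$. By (4), there is a set $H'\subseteq H_h$ of cost $O(K^{1/4})\nu(h)$ such that $C_h\cup H'$ serves $\Sigma_h$. So $C_h\cup\mathrm{core}(h)\cup H'$ is feasible.

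Apply the induction hypothesis at $h$ to $\mathrm{core}(h)\cup H'$. It shows that, after the sweep visits $h$, the current solution costs at most
$$c(\mathrm{core}(h))+O(K^{1/4})\,\nu(h)+\mathrm{err}(h)$$
within $E_h$. Replacements at ancestors of $h$ only lower the total cost. The edges of $H\cap J$ outside all the regions $E_h$ are counted in $\Psi$. Hence
$$c(R)\le\sum_{h\in\mathcal H}\bigl(c(\mathrm{core}(h))+\mathrm{err}(h)\bigr)+O(K^{1/4})\,\Psi.\tag{8}$$

*Total.* Add (5), (7) and (8). The cores cancel, and (6) gives
$$c(Z\cup R\cup Q)\le c(X_0)+\mathrm{err}(b)+\sum_{h\in\mathcal H}\mathrm{err}(h)+O(\sqrt K)\sum_{y\in\Pi\cup\Pi'}\iota(y).$$
The hidden constant does not depend on $\beta$. The nodes of $\Pi\cup\Pi'$ are troubled, and they lie outside the pairwise disjoint subtrees $T_b$ and $T_h$. So for large enough $\beta$ the right side is at most $c(X_0)+\mathrm{err}(a)$. ∎

*Proof of Theorem 4.5.* Let $Z$ be a cheapest feasible member of the list at the root. For a non-root node $b$, put $\mu(b)=\iota(b)+\iota(\mathrm{parent}(b))$. By (3), $\sum_b\mu(b)\le51\,c(H)$. Define
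$$p_e=\frac{\eta}{51\,d\Delta}\sum_{b:\ e\in\mathrm{cut}(b)}\mu(b).$$
This vector is zero on $H$, and Lemma 4.3 gives $p\cdot x\le\eta\,c(H)$. Neither $Z$ nor $p$ depends on $X$.

Apply Lemma 6.1 at the root, with the empty context and $X_0=X$:
$$c(Z)-c(X)\le\beta\sqrt K\sum_{b\text{ bad}}\mu(b)\le\frac{\beta}{\sqrt K}\sum_b\mu(b)\,|X\cap\mathrm{cut}(b)|.$$
For $K\ge(51\,d\Delta\beta/\eta)^2$, the right side is at most $p(X)$. ∎

This completes the proof of Theorem 1.3, and with it the proofs of Theorem 1.1 and Corollary 1.2.

**Comments.** Unlike the scheme of [BK16], ours is not efficient: the exponent of its running time depends on $k$ and $\epsilon$. We also do not handle arbitrary pairwise requirements, since Lemma 2.5 needs a bounded number of roots. Vertex costs would need a further idea, because the sweep would pay for a shared boundary vertex once in every region that uses it.
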